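\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[width=15cm,height=22cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[nameinlink,capitalise,noabbrev]{cleveref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
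\DeclareMathOperator{\End}{End}
\newcommand{\step}[2]{\medskip\noindent\emph{\textbf{Step~#1.} #2.}}

\title{Normal boxes and differentiability: \\
universal differentiability sets in all Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    We prove that every Carnot group contains a compact set of Minkowski dimension one in which each real-valued Lipschitz function has a point of Pansu differentiability.
    Even the existence of a null set with this property was open, already for the free group of rank~$2$ and step~$3$.
    Earlier constructions follow horizontal lines, which bad Lie brackets make too rigid in higher step.
    We replace the lines by chains of \emph{normal boxes}, a device used by Beauchard and Marbach for small-time local controllability.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

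\subsection{Lipschitz functions on Carnot groups}

Let $\G$ be a Carnot group, that is, a connected and simply connected Lie group whose Lie algebra is stratified: $\g = V_1 \oplus \dotsb \oplus V_r$ with $[V_1,V_i] = V_{i+1}$ and $V_{r+1} = \{0\}$.
We call $\dim V_1$ its rank and $r$ its step.
A scalar product on $V_1$ defines a left-invariant Carnot--Carath\'eodory distance $d$.
We write $e$ for the identity, $\norm{x} := d(e,x)$, and $\pi : \G \to V_1$ for the homomorphism sending $x$ to the first component of $\log x$.
A ball of radius $\rho$ has Haar measure proportional to $\rho^Q$, where $Q := \sum_i i \dim V_i$.

\begin{definition}
    A function $f : \G \to \R$ is \emph{differentiable} at $x$ when there is a linear form $\mathcal{L}$ on $V_1$ such that $f(xy) = f(x) + \mathcal{L}(\pi(y)) + o(\norm{y})$ as $y \to e$.
    A set $N \subset \G$ is a \emph{universal differentiability set} when every Lipschitz function $f : \G \to \R$ is differentiable at some point of $N$.
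\end{definition}

By Pansu's theorem \cite{Pansu1989}, every set of positive Haar measure is a universal differentiability set.
We study the question, left open by \cite{PS2017,LPS2019,PS2020}, of whether every Carnot group other than $\R$ contains such a set of measure zero, and how small it can be.

\subsection{Statement of the main results}

Recall that the upper Minkowski dimension of a bounded set is $\limsup_{\rho \to 0} \log \mathcal{N}(\rho) / \log (1/\rho)$, where $\mathcal{N}(\rho)$ is the least number of balls of radius $\rho$ which cover it.

\begin{theorem}
    \label{thm:main}
    Every Carnot group contains a compact universal differentiability set whose upper Minkowski dimension and Hausdorff dimension for $d$ are both equal to $1$.
\end{theorem}

Since $Q \geq 2$ unless $\G = \R$, this answers the question above.

\begin{corollary}
    Every Carnot group other than $\R$ contains a compact universal differentiability set of Haar measure zero.
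\end{corollary}

The value $1$ is optimal.
Indeed, let $t$ be a nonzero linear form composed with $\pi$.
If $N$ has zero one-dimensional Hausdorff measure, then $t(N)$ is Lebesgue null.
By Zahorski's theorem \cite{Zahorski1946}, some Lipschitz $\varphi : \R \to \R$ is differentiable at no point of $t(N)$, and then $\varphi \circ t$ is differentiable at no point of $N$.

\subsection{Comparison with known results}

\paragraph{Euclidean spaces.}
Preiss \cite{Preiss1990} discovered that $\R^n$ contains null universal differentiability sets when $n \geq 2$.
Dor\'e and Maleva made them compact \cite{DM2011} and of Hausdorff dimension one \cite{DM2012}.
Dymond and Maleva \cite{DyM2016} obtained Minkowski dimension one.
These proofs search for an almost maximal directional derivative along a family of lines.
They quantify an observation of Fitzpatrick \cite{Fitzpatrick1984}: a function is differentiable at any point where a unit directional derivative equals its Lipschitz constant.

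\paragraph{Carnot groups.}
Pinamonti and Speight \cite{PS2017} constructed null universal differentiability sets in the Heisenberg groups.
Le Donne, Pinamonti and Speight \cite{LPS2019} obtained sets of Hausdorff dimension one in all groups of step $2$, and showed that Fitzpatrick's observation fails in the Engel group.
Pinamonti and Speight \cite{PS2020} then treated the model filiform groups, where it fails for only one line of directions.
They also proved that, in the free group of rank $2$ and step $3$, it fails for \emph{every} horizontal direction.

To our knowledge, these are the strongest previous results.
\Cref{thm:main} removes all assumptions on the group.
Its compactness and Minkowski bound appear to be new even for the Heisenberg groups.

\paragraph{Bad brackets.}
The failures above have a control-theoretic explanation.
A horizontal curve with velocity $X_0 + u$, where $u \perp X_0$, is a trajectory of a control system with drift $X_0$, and the line is the trajectory $u = 0$.
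Beauchard and Marbach \cite{BM2026} split a basis of the free Lie algebra into good brackets, whose coordinates can be steered freely, and bad brackets, whose coordinates are nonnegative for every control.
The simplest obstruction is $\ad_{X_1}^2(X_0)$, with coordinate $\frac12 \int (\int u_1)^2$.
It vanishes on the line, so the end of a straight segment cannot be moved to one side of it.

The way around this in \cite[Sections 3.4--3.6]{BM2026} is to shift the bad coordinates to nonzero values, around which they can be moved in both directions.
The resulting \emph{normal box} is repeated many times to follow a prescribed trajectory, and Brouwer's theorem removes the error.
The repetition of a control pattern goes back to Kawski \cite{Kawski1987} and Agrachev--Gamkrelidze \cite{AG1993}.
This is the idea on which our proof is built, see \cref{lem:box,lem:repetition}.
We prove the versions we need directly, so the classification of \cite{BM2026} is not a prerequisite.

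\paragraph{Other ingredients.}
The search for a large rate of growth of $f$ comes from \cite{Preiss1990}, and the series of quadratic penalties \eqref{eq:cost} comes from the variational principle of Borwein and Preiss \cite{BP1987}.
The rescalings \eqref{eq:frame} are classical in control theory \cite{Sussmann1987}.
Boxes of variable aspect ratio also play a central role in the work of Naor and Young \cite{NY2022}.

\subsection{Organization of the paper}

\Cref{sec:def} introduces normal boxes and chains, which do not depend on the function.
In \cref{sec:construction}, we attach a point $x_f$ to each $1$-Lipschitz function $f$.
We prove in \cref{sec:diff} that $f$ is differentiable at $x_f$, and in \cref{sec:dim} that these points form a set of dimension at most one.

\section{Definitions}
\label{sec:def}

Unless stated otherwise, $\G$ is from now on a \emph{free} Carnot group of rank at least $2$.
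We fix a unit vector $X_0 \in V_1$ and let $U$ be its orthogonal complement in $V_1$.
We write $\pi(x) = t(x) X_0 + z(x)$ with $t(x) \in \R$ and $z(x) \in U$.
The maps $t$ and $z$ are $1$-Lipschitz homomorphisms.

\subsection{Frames}

Since $\G$ is free, each linear map $A$ of $V_1$ extends to an endomorphism of $\G$, still denoted by $A$.
It is $\norm{A}$-Lipschitz, where $\norm{A}$ is the operator norm on $V_1$.
For $s \in U$ and $\ell, w \geq 0$, the \emph{frame} $A(s,\ell,w)$ is the endomorphism given by
\begin{equation}
    \label{eq:frame}
    X_0 \mapsto \ell (X_0 + s)
    \qquad \text{and} \qquad
    Y \mapsto w Y \quad \text{for } Y \in U.
\end{equation}
For $\ell > 0$, one has
\begin{equation}
    \label{eq:composition}
    A(s,\ell,w) \circ A(u,\lambda,\omega) = A\Big(s + \frac{w}{\ell} u, \ell \lambda, w \omega\Big).
\end{equation}
If $A = A(s,\ell,w)$ with $0 < w \leq \ell$, then
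\begin{equation}
    \label{eq:norms}
    \norm{A} \leq (2 + \abs{s}) \ell
    \qquad \text{and} \qquad
    \norm{A^{-1}} \leq (2 + \abs{s}) / w.
\end{equation}

\subsection{Normal boxes}

For $T \geq 0$ and $u \in L^\infty((0,T);U)$, let $x_u$ be the curve starting from $e$ with left-invariant velocity $X_0 + u$.
Its endpoint $\End(u) := x_u(T)$ belongs to $\G_T := \{ t = T \}$.
We say that $u$ is \emph{regular} when $\End : L^\infty((0,T);U) \to \G_T$ has a surjective differential at $u$.

Let $\cR$ be the set of all endpoints, and $\Omega$ the set of endpoints of regular controls.
The set $\cR$ is a semigroup.
Frames with $\ell, w > 0$ act on controls by an affine bijection and a change of time, so they preserve $\cR$ and $\Omega$.

\begin{lemma}
    \label{lem:Omega}
    The set $\Omega$ is open, and $\overline{\cR}\, \Omega \cup \Omega\, \overline{\cR} \subset \Omega$.
\end{lemma}

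\begin{proof}
    By the submersion theorem, $\Omega \cap \G_T$ is open in $\G_T$.
    Invariance under the frames $A(0,\lambda,1)$ then shows that $\Omega$ is open in $\G$.
    A concatenation containing a regular control is regular, so $\cR \Omega \cup \Omega \cR \subset \Omega$.
    If $y \in \overline{\cR}$ and $g \in \Omega$, choose $y' \in \cR$ so close to $y$ that $y'^{-1} y g \in \Omega$.
    Then $yg \in y' \Omega \subset \Omega$.
    The other inclusion is symmetric.
\end{proof}

\begin{lemma}[Normal box]
    \label{lem:box}
    There exist $g_* \in \Omega$ with $\pi(g_*) = X_0$ and a $\g$-valued polynomial map $P$ such that, for all $s \in U$ and $\ell, w \geq 0$,
    \begin{equation}
        \label{eq:block}
        A(s,\ell,w)(g_*) = \exp \Big( \ell \big( X_0 + s + w P(s,\ell,w) \big) \Big).
    \end{equation}
\end{lemma}

\begin{proof}
    \step{1}{There is a regular control}
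    In the right trivialization, the differential of $\End$ at $u$ is $\delta u \mapsto \int_0^T \Ad_{x_u(\tau)} \delta u(\tau) \dd\tau$.
    Its image is the span $W_u$ of the spaces $\Ad_{x_u(\tau)} U$.
    The tangent space of $\G_T$ is the ideal $\mathfrak{n} := U \oplus [\g,\g]$, which is generated by $U$.

    Choose $T > 0$ and $u$ such that $\dim W_u$ is maximal.
    Extending $u$ cannot enlarge $W_u$, so $\Ad_{\End(u) y} U \subset W_u$ for all $y \in \cR$.
    Take $y = \exp(\tau_1(X_0+s_1)) \dotsm \exp(\tau_p(X_0+s_p))$ and differentiate at $\tau_1 = \dotsb = \tau_p = 0$.
    This shows that $\Ad_{\End(u)}^{-1} W_u$ contains $\ad_{X_0+s_1} \dotsm \ad_{X_0+s_p} U$.
    These spaces span $\mathfrak{n}$, so $W_u = \mathfrak{n}$.

    \step{2}{Construction of $g_*$}
    Using a frame, we may assume that $T = \frac12$.
    Extend $u$ to $(0,1)$ by $u(\tau) := -u(1-\tau)$, and set $g_* := \End(u)$.
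    Then $g_* \in \Omega$ and $\pi(g_*) = X_0$.

    The map $\log A(s,\ell,w)(g_*) - \ell(X_0+s)$ is polynomial in $(s,\ell,w)$.
    It vanishes for $w = 0$, since the image of $x_u$ is then a straight segment.
    It also vanishes for $\ell = 0$, since the image of $x_u$ then has velocity $wu$ and retraces its own path.
    Hence it is divisible by $\ell w$.
\end{proof}

\subsection{Repetition of blocks}

The next lemma writes a point of $\Omega$ exactly as a product of many small copies of $g_*$.
No relation is required between their lengths $\lambda_i$ and their widths $\omega_i$.

\begin{lemma}[Repetition]
    \label{lem:repetition}
    For each compact $\cK \subset \Omega$, there exists $C_\cK \geq 1$ with the following property.
    Let $g \in \cK$, let $u_\pm \in U$ have norm at most $1$, and let $0 = \tau_0 < \dotsb < \tau_m = t(g)$.
    Assume that $\lambda_i := \tau_i - \tau_{i-1} \leq 1/C_\cK$, and let $\omega_1, \dotsc, \omega_m \in (0,1/C_\cK]$.

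    Then there is a $C_\cK$-Lipschitz map $u : [0,t(g)] \to U$, bounded by $C_\cK$, with $u(0) = u_-$ and $u(t(g)) = u_+$, such that the products
    \begin{equation}
        y_j := A(u(\tau_1),\lambda_1,\omega_1)(g_*) \dotsm A(u(\tau_j),\lambda_j,\omega_j)(g_*)
    \end{equation}
    satisfy $y_m = g$ and $\norm{y_j} \leq C_\cK$ for all $j$.
\end{lemma}

\begin{proof}
    By \eqref{eq:composition}, applying $A(0,1/t(g),1)$ only rescales the data by bounded factors.
    So we may assume that $t(g) = 1$, provided that we allow $\abs{u_\pm} \leq b$ for a fixed $b$.
    By compactness, it suffices to treat $g$ in a neighborhood of a point $g^0 = \End(u^0)$, with $u^0$ regular.

    The differential of $\End$ at $u^0$ is continuous for the $L^1$ norm.
    Hence there are smooth maps $\varphi_1, \dotsc, \varphi_p$, compactly supported in $(0,1)$, such that $\Psi_0(\alpha) := \End(u^0 + \sum \alpha_l \varphi_l)$ is a diffeomorphism from a neighborhood of a closed ball $D$ centered at $0$ onto a neighborhood of $g^0$ in $\G_1$.
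    By Brouwer's theorem, $g^0$ has a neighborhood in $\G_1$ which is contained in $\Psi(D)$ for every continuous $\Psi : D \to \G_1$ close enough to $\Psi_0$ in the uniform norm.

    Let $\delta > 0$.
    Mollifying $u^0$ and modifying it near $0$ and $1$, we obtain $u^1$ with boundary values $u_\pm$, with $\norm{u^1 - u^0}_{L^1} \leq \delta$ and $\norm{u^1}_{L^\infty} \leq \norm{u^0}_{L^\infty} + b$, and with a Lipschitz bound independent of $u_\pm$.
    For $\alpha \in D$, let $\Psi(\alpha) \in \G_1$ be the product $y_m$ associated with $u := u^1 + \sum \alpha_l \varphi_l$.

    By \eqref{eq:block}, $y_j$ is the position at time $\tau_j$ of the curve whose velocity on $(\tau_{i-1},\tau_i)$ is
    \begin{equation*}
        X_0 + u(\tau_i) + \omega_i P(u(\tau_i),\lambda_i,\omega_i).
    \end{equation*}
    This velocity is uniformly bounded, and hence so are the $y_j$.
    Its $L^1$ distance to $X_0 + u^0 + \sum \alpha_l \varphi_l$ is at most $\delta + C(\delta) \max_i (\lambda_i + \omega_i)$.
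    By Gr\"onwall's lemma, $\Psi$ is as close to $\Psi_0$ as required when $\delta$, and then $\max_i (\lambda_i + \omega_i)$, are small enough.
\end{proof}

\subsection{Choice of the constants}

Let $C_0$ be the constant of \cref{lem:repetition} for the compact set $\{ g_* \}$.
Define the compact sets
\begin{align*}
    \cD &:= \big\{ y \in \overline{\cR} \mid y^{-1} g_* \in \overline{\cR}, \ \norm{y} \leq C_0 \big\}, \\
    \cT &:= \big\{ A(s,\ell,w) \mid \abs{s} \leq 3, \ \ell, w \in [\tfrac12, 2] \big\}.
\end{align*}
Note that $e \in \cD$ and $t(\cD) \subset [0,1]$.
Let $\cD_\varepsilon$ be the closed $\varepsilon$-neighborhood of $\cD$.
By \cref{lem:Omega} and compactness, we can fix $\varepsilon \in (0,\frac14]$ such that
\begin{equation}
    \label{eq:K}
    \cK := \{ g_* \} \cup \big\{ T(g_*)\, y, \ \ y^{-1} g_*\, T(g_*) \mid T \in \cT, \ y \in \cD_\varepsilon \big\}
\end{equation}
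is a compact subset of $\Omega$.
One has $t(\cK) \subset [\frac14, 4]$.
Let $C_1 \geq \max(C_0, C_\cK)$ be a bound for $\norm{\cdot}$ on $\cK \cup \cD_\varepsilon$.
We fix an integer $M$ and two numbers $k_*$ and $\gamma$ by
\begin{equation}
    \label{eq:constants}
    M \geq (16 C_1 / \varepsilon)^4,
    \qquad
    k_* := (200 M)^4,
    \qquad
    \gamma := \frac{1}{320 M k_*}.
\end{equation}
We also fix integers $n_*$ and $n_0$ with $(2M)^{n_*} \geq 2M/\gamma$ and $n_0^{3/4} \geq 2/\gamma$.
For $n \geq n_0$, set
\begin{equation}
    h_n := (2M)^{-n}
    \qquad \text{and} \qquad
    K_n := n^{3/4},
\end{equation}
and let $\cY_n$ be a maximal $1/K_n$-separated subset of $\cD_\varepsilon$.
Thus $\# \cY_n \leq C K_n^Q$.
Here and below, $c$ and $C$ denote positive constants which depend only on $\G$ and on the choices just made.

\subsection{Seeds, links and chains}

\begin{definition}[Seeds and links]
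    A \emph{seed} of \emph{generation} $n \geq n_0$, \emph{level} $k \in [k_*, K_n]$ and \emph{slope} $s \in U$ is a triple $(a,A,g)$, where $a \in \G$, $g \in \cK$ and
    \begin{equation}
        A = A(s, k h_n, k^{1/4} h_n).
    \end{equation}
    It goes from $a$ to $b := a A(g)$, and its \emph{length} is $t(b) - t(a) = t(g) k h_n$.
    It is \emph{long} when $k \geq 2 M k_*$, and \emph{short} otherwise.
    A \emph{link} is a seed with $g = g_*$.
\end{definition}

\begin{lemma}[Subdivision]
    \label{lem:subdivision}
    Let $(a,A,g)$ be a seed as above.
    Let $n' \geq n$ and $k_1, \dotsc, k_m \in [k_*, K_{n'}]$ be such that the numbers $k_i h_{n'}$ are at most $k h_n / M$ and add up to the length of the seed.
    Let $\sigma_\pm \in U$ satisfy $\abs{\sigma_\pm - s} \leq k^{-3/4}$.

    Then there are points $a = a_0, \dotsc, a_m = b$ and vectors $\sigma_- = \sigma_0, \dotsc, \sigma_m = \sigma_+$ such that $a_{i-1}$ is joined to $a_i$ by a link of generation $n'$, level $k_i$, slope $s_i$ and frame $A_i$, where:
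    \begin{enumerate}[label=\textup{(\roman*)}]
        \item $\abs{s_i - s} \leq C_1 k^{-3/4}$ and $\abs{\sigma_{i-1} - s_i} + \abs{\sigma_i - s_i} \leq \frac12 k^{-3/4}$;
        \item $\norm{A^{-1} A_i} \leq 2 M^{-1/4}$ and $\norm{A^{-1}(a^{-1} a_i)} \leq C_1$;
        \item if $g = g_*$, then $a_i \in a A(\cD)$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Set $\lambda_i := k_i h_{n'} / (k h_n) \leq 1/M$ and $\omega_i := (h_{n'}/h_n)^{3/4} \lambda_i^{1/4} \leq M^{-1/4}$.
    Apply \cref{lem:repetition} with $u_\pm := k^{3/4}(\sigma_\pm - s)$, for the compact set $\{g_*\}$ if $g = g_*$ and for $\cK$ otherwise.
    Set
    \begin{equation*}
        a_i := a A(y_i),
        \qquad
        A_i := A \circ A(u(\tau_i),\lambda_i,\omega_i),
        \qquad
        \sigma_i := s + k^{-3/4} u(\tau_i).
    \end{equation*}
    By \eqref{eq:composition}, $A_i = A(\sigma_i, k_i h_{n'}, k_i^{1/4} h_{n'})$.
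    Items (i) and (ii) follow from the bounds on $u$ and $y_i$ and from \eqref{eq:constants}.
    Item (iii) holds because $y_i$ and $y_i^{-1} y_m$ are products of elements of $\cR$.
\end{proof}

For each choice of the data, we fix one such subdivision once and for all.

\begin{definition}[Chains]
    A \emph{chain} is a finite sequence of links of the same generation, each starting where the previous one ends, with a vector of $U$ attached to each vertex, such that:
    \begin{itemize}
        \item the levels of adjacent links differ by a factor at most $2$;
        \item a link of level $k$ and slope $s$ satisfies $\abs{\sigma - s} \leq k^{-3/4}$ for the vectors $\sigma$ at both its ends.
    \end{itemize}
    A link of the chain is \emph{interior} when it is neither the first nor the last one.
\end{definition}

\begin{lemma}[Detours]
    \label{lem:detour}
    Let $(a,A,g_*)$ be an interior link of a chain.
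    Let $a^-$ be the start of the previous link and $a^+$ the end of the next one.
    Then $\norm{A^{-1}(a^{-1} a^-)} \leq C_1$ and, for every $p \in a A(\cD_\varepsilon)$, there are seeds with frame $A$ going from $a^-$ to $p$ and from $p$ to $a^+$.
\end{lemma}

\begin{proof}
    Let $A^\pm$ be the frames of the two neighbors.
    Their slopes differ from that of $A$ by at most $(1 + 2^{3/4}) k^{-3/4}$, so $T^\pm := A^{-1} A^\pm \in \cT$ by \eqref{eq:composition}.
    For $p = a A(y)$, one has $(a^-)^{-1} p = A(T^-(g_*) y)$ and $p^{-1} a^+ = A(y^{-1} g_* T^+(g_*))$.
    We conclude by \eqref{eq:K}, taking $y = e$ for the first claim.
\end{proof}

We use \cref{lem:subdivision} in three ways.

\paragraph{The initial chain of a long seed.}
Let $J \geq 1$ be the largest integer with $2^J k_* \leq k/M$.
We subdivide with $n' = n$ and $\sigma_\pm = s$, into links of successive levels
\begin{equation*}
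    k_*, 2k_*, \dotsc, 2^J k_*, \ k', \dotsc, k', \ 2^J k_*, \dotsc, 2k_*, k_*,
\end{equation*}
for a fixed choice of $k' \in [2^{J-1} k_*, 2^J k_*]$.
This is possible because the two tapered parts leave a length at least $(\frac14 - \frac4M) k h_n \geq 2^J k_* h_n$.
The result is a chain.
It has at most $16M$ middle links, so its levels satisfy
\begin{equation}
    \label{eq:taper}
    \sum_i k_i^{-1/4} \leq 17 M k_*^{-1/4} \leq \frac{1}{10}.
\end{equation}

\paragraph{The refinement of a chain.}
We subdivide each link of a chain of generation $n$ into \emph{children} of generation $n+1$, taking for $\sigma_\pm$ the vectors attached to its ends.
A link of level $k$ gets $M$ children of level $2k$ if $2k \leq K_{n+1}$, and $2M$ children of level $k$ otherwise.
This rule keeps the ratio of adjacent levels at most $2$.
By item (i), the children form a chain.

\paragraph{The uniform subdivision of a short seed.}
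We subdivide with $n' = n + n_*$ and $\sigma_\pm = s$, into links of a common level in $[1/\gamma, 2/\gamma]$.
This is possible because $2 h_{n'} / \gamma \leq h_n / M$, while the seed has length at least $h_n$.

\section{Construction of the point}
\label{sec:construction}

The main theorem reduces to the following statement.

\begin{theorem}
    \label{thm:free}
    One can attach a point $x_f \in \G$ to each $1$-Lipschitz function $f : \G \to \R$, so that:
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item $f$ is differentiable at $x_f$;
        \item for each $n \geq n_0$, the set of all the points $x_f$ is covered by at most $h_n^{-1} \exp(C n^{15/16} \log n)$ balls of radius $C K_n h_n$.
    \end{enumerate}
\end{theorem}

\begin{proof}[Proof of \cref{thm:main}]
    Let $N$ be the closure of the set of the points $x_f$.
    It is a compact universal differentiability set.
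    Since $h_n = (2M)^{-n}$, item (ii) shows that its upper Minkowski dimension is at most $1$.

    Now let $\mathbb{H}$ be any Carnot group of rank at least $2$.
    It is a quotient $q : \G \to \mathbb{H}$ of the free group with the same first layer and step.
    The map $q$ is $1$-Lipschitz and commutes with $\pi$.
    Each $y \in \mathbb{H}$ has a preimage of the same norm, obtained by lifting a geodesic.
    Hence, if $f \circ q$ is differentiable at $x$, then $f$ is differentiable at $q(x)$.
    So $q(N)$ is a compact universal differentiability set of upper Minkowski dimension at most $1$.

    In rank $1$, the group is $\R$ and we take $[0,1]$.
    In all cases the Hausdorff dimension is at least~$1$, as explained in the introduction.
\end{proof}

We fix a $1$-Lipschitz function $f$.
The constants $c$ and $C$ never depend on it.

\subsection{Description of the mechanism}

We measure the growth of $f$ along a link, after subtracting a cost for its slope and a reference rate.
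At generation $n$, we work up to an error $h_n$.
A link of level $k$ has width $k^{1/4} h_n$, which is much larger than $h_n$, while bending it costs about $k^{-1/2} h_n$, which is much smaller.

So, if $f$ is not affine up to $O(h_n)$ near a link along which it grows at the reference rate, then a detour through a nearby point has one half along which $f$ grows faster.
We restart from that half with a higher reference rate.
Since $f$ is Lipschitz, the total increase of the rate is bounded.
Restarts are therefore rare, which bounds the dimension.
They also take place at higher and higher levels, which gives differentiability.

\subsection{Gains and states}

A bounded sequence $(c_i)_{i \geq 1}$ in $U$, whose terms we call \emph{anchors}, defines the \emph{cost}
\begin{equation}
    \label{eq:cost}
    \Lambda(s) := \abs{s}^2 + \sum_{i \geq 1} 2^{-i} \abs{s - c_i}^2.
\end{equation}
It satisfies
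\begin{equation}
    \label{eq:taylor}
    \Lambda(s') = \Lambda(s) + \nabla \Lambda(s) \cdot (s' - s) + 2 \abs{s' - s}^2.
\end{equation}
Let $a, b \in \G$ with $L := t(b) - t(a) > 0$, and let $\bar{s} := (z(b) - z(a))/L$ be their mean slope.
For a \emph{reference} $v \in \R$, their \emph{gain} is
\begin{equation}
    \Gamma(a,b;v) := f(b) - f(a) - L \big( \Lambda(\bar{s}) + v \big).
\end{equation}
The gain of a seed is that of its two ends.
For a link, $\bar{s} = s$ because $\pi(g_*) = X_0$.
For a general seed, \eqref{eq:constants} gives
\begin{equation}
    \label{eq:meanslope}
    \abs{\bar{s} - s} = k^{-3/4} \frac{\abs{z(g)}}{t(g)} \leq 1
    \qquad \text{and} \qquad
    2 L \abs{\bar{s} - s}^2 \leq 8 C_1^2 k^{-1/2} h_n \leq h_n.
\end{equation}

In a subdivision, $\bar{s}$ is the average of the $s_i$ weighted by the lengths $\ell_i$ of the links.
By \eqref{eq:taylor}, subdividing lowers the total gain by $2 \sum \ell_i \abs{s_i - \bar{s}}^2 \leq 2 \sum \ell_i \abs{s_i - s}^2$.
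Hence, by \cref{lem:subdivision},
\begin{equation}
    \label{eq:price}
    \sum_i \Gamma(a_{i-1},a_i;v) \geq \Gamma(a,b;v) - 2 C_1^2 k^{-3/2} L,
    \qquad \text{where} \quad
    2 C_1^2 k^{-3/2} L \leq \frac{h_n}{20}.
\end{equation}

\begin{definition}[States]
    A \emph{state} consists of a seed of some generation $n$, a sequence of anchors and a reference, such that the gain of the seed is at least $h_n$ if it is long, and at least $h_n / 10$ if it is short.
\end{definition}

\begin{lemma}
    \label{lem:apriori}
    If a seed of generation $n$ and slope $s$ has gain at least $-3 h_n$ for the reference $v$, then $\abs{s}^2 + v \leq C$, and more precisely $\frac12 \abs{s}^2 + v \leq C$ with a constant independent of $v$.
\end{lemma}

\begin{proof}
    By \eqref{eq:norms}, $f(b) - f(a) \leq C_1 \norm{A} \leq 4 C_1 (2 + \abs{s}) L$.
    Since $\Lambda(\bar{s}) \geq \abs{\bar{s}}^2$, $L \geq h_n$ and $\abs{\bar{s} - s} \leq 1$, we obtain $\abs{s}^2 + v \leq C (1 + \abs{s})$.
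    This gives $\frac12 \abs{s}^2 + v \leq C$.
    It also gives $\abs{s}^2 + v \leq C$ as soon as $v$ is bounded from below, which is the only case in which we bound $\abs{s}$.
\end{proof}

We will use \cref{lem:apriori} in the form $\frac12 \abs{s}^2 + v \leq C$, which holds without any assumption on $v$.

\subsection{Episodes}

An \emph{episode} transforms a state into a new state.
It also designates an \emph{exit link}, which has the same frame as the new seed.
The anchors are kept unless stated otherwise.
Consider a state of generation $m$, with reference $v$.

\subsubsection{Short episodes}

Assume that the seed is short.
Its length is less than $8 M k_* h_m$.
By \eqref{eq:price}, the links of its uniform subdivision have total gain at least $h_m / 20$.
So one of them has a gain at least $2 \gamma$ times its length.
We take it as exit link and as new seed, with the new reference $v + \gamma$.
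Its level is at least $1/\gamma$, so its new gain is at least $h_{m+n_*}$.
We have obtained a state.

\subsubsection{Long episodes}

Assume that the seed is long.
We maintain a \emph{current chain}, each link of which carries its own reference.
These references form a step function $v(\cdot)$ of the coordinate $t$.
We write $\Gamma(a,b)$ for the gain computed with the average of $v(\cdot)$ over $[t(a),t(b)]$.

At first, the current chain is the initial chain of the seed, and a link of level $\kappa$ carries the reference $v + \kappa^{-5/4}$.
For $n = m, m+1, \dotsc$, we apply the following operations to the current chain, which has generation $n$.

\begin{enumerate}[label=\textbf{(\Alph*)},leftmargin=2.5em]
    \item \emph{Test.}
    We stop in each of the following cases.
    \begin{itemize}
        \item A link has gain larger than $h_n$, or $n = m$ and the first or last link has gain larger than $h_n / 10$.
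        This link is the exit link and the new seed.

        \item For an interior link $(a,A,g_*)$ and some $p \in a A(\cY_n)$, one has $\Gamma(a^-,p) > h_n$ or $\Gamma(p,a^+) > h_n$.
        This link is the exit link, and the new seed is the corresponding detour of \cref{lem:detour}.
    \end{itemize}
    The new reference is the average of $v(\cdot)$ over the new seed.

    \item \emph{Pruning.}
    Call a link \emph{poor} when its gain is less than $-3 h_n$.
    Delete the first link, the last link, the poor links and their neighbors.
    Among the maximal runs of consecutive remaining links, \emph{retain} one whose total gain is at least $h_n / 2$.

    \item \emph{Change of anchor.}
    Suppose that a retained link, with level $k$, slope $s$ and reference $v'$, satisfies $k \geq 8^{i+1}$ and $\abs{s - c_i} \geq 2^{-i}$ for some $i \geq 1$.
    We stop, with this link as exit link and new seed.
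    We replace $c_i$ by $s$, and the new reference is $v' + 8^{-i}/2$.

    \item \emph{Timeout.}
    If $n = 2m$, we stop, with any retained link as exit link and new seed.
    If it has level $k$ and reference $v'$, the new reference is $v' - 4/k$.

    \item \emph{Refinement.}
    The new current chain is the refinement of the retained run.
    The children of a link of level $k$ and reference $v'$ carry the reference $v' - 2 C_1^2 k^{-3/2}$.
\end{enumerate}

\begin{lemma}
    Operation \textup{(B)} is always possible, and a long episode ends with a state.
\end{lemma}

\begin{proof}
    Assume that (A) has not stopped the episode at generation $n$.
    We claim that the total gain of the current chain exceeds by at least $\frac35 h_n$ the sum of the bounds that (A) imposes on its first and last links.
    For $n = m$, the total gain is at least $(1 - \frac1{20} - \frac1{10}) h_n$ by \eqref{eq:price} and \eqref{eq:taper}, and the two bounds are $h_n/10$.
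    For $n > m$, operation (E) does not lower the total gain, by \eqref{eq:price}.
    So this total is at least $h_{n-1}/2 = M h_n$, and the two bounds are $h_n$.
    The claim follows in both cases.

    Let $\beta$ be the number of poor links.
    Each has gain less than $-3 h_n$ and has at most two neighbors, of gain at most $h_n$ each.
    Hence the remaining links have total gain at least $(\frac35 + \beta) h_n$.
    They form at least one and at most $\beta + 1$ runs, so one run has gain at least $h_n / 2$.

    The episode stops by generation $2m$.
    If it stops in (A), we obtain a state, because the first and last links of an initial chain are short.
    In (C), the cost of the slope $s$ decreases by at least $8^{-i}$, so the new gain is at least $-3 h_n + k h_n 8^{-i}/2 \geq h_n$.
    In (D), the new gain is at least $-3 h_n + 4 h_n = h_n$.
\end{proof}

Each link of a current chain descends from a link of the initial chain, whose level we call its \emph{origin}.
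The level of a link is at least its origin, and adjacent links have origins which differ by a factor at most $2$.

\begin{lemma}
    \label{lem:references}
    In this episode, a link of generation $n$ and origin $\kappa$ carries a reference $v'$ such that
    \begin{equation}
        v + \frac12 \kappa^{-5/4} - 6 C_1^2 \sum_{m < i \leq n} i^{-9/8} \leq v' \leq v + \kappa^{-5/4}.
    \end{equation}
    If $n = 2m$, its level is at least $K_m / 2$.
\end{lemma}

\begin{proof}
    Follow the ancestors of the link.
    The refinements at which the level doubles lower the reference by at most $2 C_1^2 \sum_{j \geq 0} (2^j \kappa)^{-3/2} \leq 4 C_1^2 \kappa^{-3/2} \leq \frac12 \kappa^{-5/4}$ in total.
    If the level $k$ does not double between generations $i-1$ and $i$, then $k > K_i / 2$, and the reference is lowered by at most $6 C_1^2 i^{-9/8}$.
    Finally, at generation $2m$, either the level has doubled $m$ times or it has exceeded $K_m / 2$.
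    Since $2^m \geq K_m$, the last claim follows.
\end{proof}

\subsection{Bounds along the sequence of episodes}

We start from the link $(e,A,g_*)$ of generation $n_0$, level $K_{n_0}$ and slope $0$.
We take all anchors equal to $0$, and the reference for which the gain is $h_{n_0}$.
This reference is bounded by $C$ in absolute value, by \eqref{eq:norms}.
We then perform episodes indefinitely.

Let $m_j$, $v_j$ and $\Lambda_j$ be the generation, the reference and the cost of the $j$-th state.
If the $j$-th episode is long, let $\kappa_j$ be the origin of its exit link.
The sequence $(m_j)$ is nondecreasing.
If $m_{j+1} = m_j$, the new seed has the frame of a link of the initial chain, so the level has been divided by at least $M$.
Since all levels are at least $k_*$, it follows that $m_j \to \infty$.

\begin{proposition}
    \label{prop:bounds}
    The following statements hold.
    \begin{enumerate}[label=\textup{(\roman*)}]
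        \item All the references and anchors, and the slopes of all the seeds of states and of all the retained links, are bounded by $C$.
        \item There are finitely many short episodes, $\kappa_j \to \infty$, and $v_j$ converges to some $v_\infty$.
        \item Each anchor is changed finitely many times, and $\Lambda_j$ converges in $C^1_{\mathrm{loc}}(U)$.
        \item For each $n \geq n_0$, at most $C n^{15/16}$ indices $j$ satisfy $m_j \leq n$.
    \end{enumerate}
\end{proposition}

\begin{proof}
    We claim that $v_{j+1} - v_j \geq p_j - q_j$, with the following nonnegative numbers.
    For a short episode, $p_j := \gamma$ and $q_j := 0$.
    For a long episode,
    \begin{equation*}
        p_j := \frac15 \kappa_j^{-5/4}
        \qquad \text{and} \qquad
        q_j := 6 C_1^2 \sum_{m_j < i \leq m_{j+1}} i^{-9/8},
    \end{equation*}
    except that we add $8^{-i}/2$ to $p_j$ if the anchor $c_i$ is changed, and we add $8 m_j^{-3/4}$ to $q_j$ in case of a timeout.
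    Indeed, the new seed lies over the exit link and its neighbors, whose origins are at most $2 \kappa_j$.
    So the claim follows from \cref{lem:references}.

    A timeout doubles the generation, so $\sum q_j \leq C$.
    Hence $v_j \geq -C$.
    By \cref{lem:apriori}, $v_j \leq C$.
    Therefore $\sum p_j \leq C$ and $(v_j)$ converges.
    This proves (ii) and the first half of (iii).

    By \cref{lem:references}, the references of all links are bounded.
    \Cref{lem:apriori} then bounds the slopes of the seeds of states and of the retained links.
    Each anchor is either $0$ or one of these slopes.
    This proves (i), and the convergence of $\Lambda_j$ follows by dominated convergence in \eqref{eq:cost}.

    Finally, if $m_j \leq n$, then $p_j \geq c K_n^{-5/4} = c n^{-15/16}$, which proves (iv).
\end{proof}

\subsection{The limit point}

For each long episode, list the ancestors of the exit link, from the initial chain down to the exit link itself.
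For each short episode, list only the exit link.
Concatenating these lists gives an infinite sequence of links $(b_l, B_l, g_*)$, $l \geq 1$, which we call the \emph{lineage}.
Each of them is retained or has the frame of the seed of a state.
So their slopes are bounded by $C$.

The link of index $l+1$ comes from the subdivision of a seed with frame $B_l$.
By \cref{lem:detour}, this seed starts at a point $b_l B_l(y)$ with $\norm{y} \leq C_1$.
So \cref{lem:subdivision} gives
\begin{equation}
    \label{eq:lineage}
    \norm{B_l^{-1} B_{l+1}} \leq 2 M^{-1/4}
    \qquad \text{and} \qquad
    \norm{B_l^{-1}(b_l^{-1} b_{l+1})} \leq 2 C_1.
\end{equation}
Hence $(b_l)$ converges, and we define $x_f$ as its limit.

\begin{lemma}
    \label{lem:location}
    Consider a link $(a,A,g_*)$ of the lineage, with generation $n$ and level $k$.
    Then $d(a,x_f) \leq C K_n h_n$.
    If the next link of the lineage is one of its children in operation \textup{(E)}, then
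    \begin{equation}
        B(x_f, c\, k^{1/4} h_n) \subset a A(\cD_\varepsilon).
    \end{equation}
\end{lemma}

\begin{proof}
    Let $l$ be its index.
    By \eqref{eq:lineage} and \eqref{eq:constants},
    \begin{equation*}
        \norm{A^{-1}(b_{l+1}^{-1} x_f)} \leq 2 C_1 \sum_{i \geq 1} (2 M^{-1/4})^i \leq \frac{\varepsilon}{2}.
    \end{equation*}
    The first claim follows from \eqref{eq:lineage} and \eqref{eq:norms}.
    In the second case, $b_{l+1} \in a A(\cD)$ by \cref{lem:subdivision}~(iii).
    So $a A(\cD_\varepsilon)$ contains $x_f A(B(e,\varepsilon/2))$, and we conclude by the bound on $\norm{A^{-1}}$ in \eqref{eq:norms}.
\end{proof}

\section{Proof of the differentiability}
\label{sec:diff}

We prove item (i) of \cref{thm:free}.
We first show that $f$ is almost affine near each retained link.

\begin{lemma}[Flatness]
    \label{lem:flat}
    Let $(a,A,g_*)$ be a retained link of generation $n$ and slope $s$, in an episode with cost $\Lambda$.
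    For $t(a^-) \leq t(p) \leq t(a^+)$, set
    \begin{equation}
        \phi(p) := f(p) - \Lambda(s) t(p) - \nabla \Lambda(s) \cdot \big( z(p) - t(p) s \big) - \int_{t(a)}^{t(p)} v(\tau) \dd\tau.
    \end{equation}
    Then the oscillation of $\phi$ on $a A(\cD_\varepsilon)$ is at most $C h_n$.
\end{lemma}

\begin{proof}
    By \eqref{eq:taylor}, two points $p, p'$ with $L = t(p') - t(p) > 0$ and mean slope $\bar{s}$ satisfy
    \begin{equation}
        \label{eq:phi}
        \phi(p') - \phi(p) = \Gamma(p,p') + 2 L \abs{\bar{s} - s}^2.
    \end{equation}
    The link is retained, so it is interior, and neither it nor its two neighbors are poor.
    Summing \eqref{eq:phi} over these three links gives $\phi(a^+) - \phi(a^-) \geq -9 h_n$.

    Let $p \in a A(\cY_n)$.
    Operation (A) did not stop the episode, so both detours through $p$ have gain at most $h_n$.
    By \eqref{eq:phi} and \eqref{eq:meanslope},
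    \begin{equation*}
        \phi(p) - \phi(a^-) \leq 2 h_n
        \qquad \text{and} \qquad
        \phi(a^+) - \phi(p) \leq 2 h_n.
    \end{equation*}
    Hence $-11 h_n \leq \phi(p) - \phi(a^-) \leq 2 h_n$.

    Finally, $\phi$ is $C$-Lipschitz by \cref{prop:bounds}~(i), and every point of $a A(\cD_\varepsilon)$ lies within $\norm{A} / K_n \leq C h_n$ of $a A(\cY_n)$.
\end{proof}

\begin{proof}[Proof of \cref{thm:free}~\textup{(i)}]
    \step{1}{One link in each generation}
    After the last short episode, the generation increases by $0$ or $1$ from each link of the lineage to the next.
    So, for all large $n$, the lineage has a last link $\mu_n$ of generation $n$, and the following link is a child of $\mu_n$ in operation (E).
    In particular, $\mu_n$ is retained and did not trigger operation (C).

    Let $k_n$ and $s_n$ be its level and its slope, and let $j(n)$ be the index of its episode.
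    Then $j(n) \to \infty$ and $\mu_n$ has origin $\kappa_{j(n)}$.
    By \cref{prop:bounds}~(ii), $k_n \geq \kappa_{j(n)} \to \infty$.

    \step{2}{Convergence of the affine parts}
    Fix $i \geq 1$.
    For large $n$, the anchor $c_i$ has its final value and $k_n \geq 8^{i+1}$.
    Since (C) was not triggered, $\abs{s_n - c_i} < 2^{-i}$.
    Hence $(s_n)$ is a Cauchy sequence.
    By \cref{prop:bounds}~(iii), the linear forms
    \begin{equation*}
        \mathcal{L}_n(\pi(y)) := \big( \Lambda_{j(n)}(s_n) + v_\infty \big) t(y) + \nabla \Lambda_{j(n)}(s_n) \cdot \big( z(y) - t(y) s_n \big)
    \end{equation*}
    converge to a linear form $\mathcal{L}$.

    Let $\eta_n$ be the maximum of $\abs{v' - v_\infty}$ over the references $v'$ of $\mu_n$ and of its two neighbors.
    Their origins are at least $\kappa_{j(n)}/2$.
    So $\eta_n \to 0$, by \cref{lem:references} and \cref{prop:bounds}~(ii).

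    \step{3}{Conclusion}
    Let $\rho_n := c\, k_n^{1/4} h_n$ be the radius given by \cref{lem:location} for $\mu_n$.
    It tends to $0$, since $k_n \leq K_n$.
    By \cref{lem:flat}, for $\norm{y} < \rho_n$,
    \begin{equation}
        \label{eq:final}
        \abs{f(x_f y) - f(x_f) - \mathcal{L}_n(\pi(y))} \leq C h_n + \eta_n \norm{y}.
    \end{equation}
    Given $y \neq e$ close to $e$, choose the largest $n$ such that $\norm{y} < \rho_n$.
    Then $n \to \infty$ as $y \to e$.
    Moreover $\norm{y} \geq \rho_{n+1}$, so $h_n \leq C k_{n+1}^{-1/4} \norm{y} = o(\norm{y})$.
    Together with \eqref{eq:final} and $\mathcal{L}_n \to \mathcal{L}$, this shows that $f$ is differentiable at $x_f$.
\end{proof}

\section{Proof of the dimension bound}
\label{sec:dim}

We prove item (ii) of \cref{thm:free}.
The function $f$ decides which links are kept and when to restart, but it has no influence on the subdivisions.

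\begin{proof}[Proof of \cref{thm:free}~\textup{(ii)}]
    \step{1}{The choices made in one episode}
    To a long seed, associate the links of its whole initial chain and of all the successive refinements of that chain.
    To a short seed, associate the links of its uniform subdivision.
    This family depends only on the seed.
    It contains every link considered during an episode starting from that seed, because the children of a link depend only on the link and on the vectors attached to its ends.

    A seed of generation $m$ has length at most $4 K_m h_m$, and a link of generation $m'$ has length at least $h_{m'}$.
    So the family has at most $4 K_m h_m / h_{m'}$ links of generation $m'$.
    Once the exit link is known, there are at most $1 + 2 \# \cY_{m'}$ possibilities for the new seed.

    \step{2}{The number of possible links}
    Fix $n \geq n_0$.
    Consider a link of generation $n$ in the lineage of some $f$, and let $j$ be the index of its episode.
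    By \cref{prop:bounds}~(iv), $j \leq J := C n^{15/16}$.
    There are at most $J n^J$ possibilities for $j$ and the generations $n_0 = m_1 \leq \dotsb \leq m_j \leq n$.

    The first seed does not depend on $f$.
    We apply Step~1 to each of the first $j - 1$ episodes, and then to the choice of the link in the $j$-th one.
    The ratios of the numbers $h_m$ telescope.
    So, as $f$ varies, the number of such links is at most
    \begin{equation*}
        J n^J \big( C K_n^{Q+1} \big)^J \, \frac{h_{n_0}}{h_n}
        \leq h_n^{-1} \exp \big( C n^{15/16} \log n \big).
    \end{equation*}

    \step{3}{The covering}
    Along a lineage, the generation increases by at most $n_*$ at each step.
    So every lineage contains a link whose generation is between $n$ and $n + n_*$.
    By \cref{lem:location}, $x_f$ lies within $C K_n h_n$ of the start of that link.
    Summing the bound of Step~2 over these $n_* + 1$ generations concludes the proof.
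\end{proof}

\begin{thebibliography}{99}

\bibitem{AG1993}
A.~Agrachev and R.~Gamkrelidze.
Local controllability and semigroups of diffeomorphisms.
\emph{Acta Appl. Math.}, 32:1--57, 1993.

\bibitem{BM2026}
K.~Beauchard and F.~Marbach.
Factor-parity Hall sets and controllability: a classification of good and bad brackets.
arXiv:2609.04056, 2026.

\bibitem{BP1987}
J.~Borwein and D.~Preiss.
A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions.
\emph{Trans. Amer. Math. Soc.}, 303:517--527, 1987.

\bibitem{DM2011}
M.~Dor\'e and O.~Maleva.
A compact null set containing a differentiability point of every Lipschitz function.
\emph{Math. Ann.}, 351:633--663, 2011.

\bibitem{DM2012}
M.~Dor\'e and O.~Maleva.
A compact universal differentiability set with Hausdorff dimension one.
\emph{Israel J. Math.}, 191:889--900, 2012.

\bibitem{DyM2016}
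M.~Dymond and O.~Maleva.
Differentiability inside sets with Minkowski dimension one.
\emph{Michigan Math. J.}, 65:613--636, 2016.

\bibitem{Fitzpatrick1984}
S.~Fitzpatrick.
Differentiation of real-valued functions and continuity of metric projections.
\emph{Proc. Amer. Math. Soc.}, 91:544--548, 1984.

\bibitem{Kawski1987}
M.~Kawski.
A necessary condition for local controllability.
\emph{Contemp. Math.}, 68:143--155, 1987.

\bibitem{LPS2019}
E.~Le Donne, A.~Pinamonti and G.~Speight.
Universal differentiability sets and maximal directional derivatives in Carnot groups.
\emph{J. Math. Pures Appl.}, 121:83--112, 2019.

\bibitem{NY2022}
A.~Naor and R.~Young.
Foliated corona decompositions.
\emph{Acta Math.}, 229:55--200, 2022.

\bibitem{Pansu1989}
P.~Pansu.
M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un.
\emph{Ann. of Math.}, 129:1--60, 1989.

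\bibitem{PS2017}
A.~Pinamonti and G.~Speight.
A measure zero universal differentiability set in the Heisenberg group.
\emph{Math. Ann.}, 368:233--278, 2017.

\bibitem{PS2020}
A.~Pinamonti and G.~Speight.
Universal differentiability sets in Carnot groups of arbitrarily high step.
\emph{Israel J. Math.}, 240:445--502, 2020.

\bibitem{Preiss1990}
D.~Preiss.
Differentiability of Lipschitz functions on Banach spaces.
\emph{J. Funct. Anal.}, 91:312--345, 1990.

\bibitem{Sussmann1987}
H.~Sussmann.
A general theorem on local controllability.
\emph{SIAM J. Control Optim.}, 25:158--194, 1987.

\bibitem{Zahorski1946}
Z.~Zahorski.
Sur l'ensemble des points de non-d\'erivabilit\'e d'une fonction continue.
\emph{Bull. Soc. Math. France}, 74:147--178, 1946.

\end{thebibliography}

\end{document}
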